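\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\eu}{\mathrm{eu}}
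\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\inv}{\mathrm{inv}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\BarC}{Bar}
\DeclareMathOperator{\Cobar}{Cobar}

\title[The Steinberg Hopf algebra of the integers]{Canonical forms and the structure of the Steinberg Hopf algebra of the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the dual of the Steinberg Hopf algebra of $\Z$ is the free product of a free algebra and an explicit algebra of canonical forms. This enlarges the lower bound of Patzt--Willwacher and Brown--Panzer--Portner for every PID in $\C$, and proves the injectivity conjecture of Brown--Chan--Galatius--Payne. Over $\Z$ the enlarged bound is exact in rank $n$ up to degree $2n+4$.
\end{abstract}

\maketitle

\tableofcontents

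\section{Introduction}

We study the Hopf algebra formed by the Steinberg homology of the general linear groups. For a PID $R$ with fraction field $F$ put
\[
\cH_R=\bigoplus_n H_{\bullet-n}(\GL(n,R);\St_n(F)\otimes\Q).
\]
This space is bigraded by the rank $n$ and the degree $\bullet$. It is a graded commutative Hopf algebra by work of Ash--Miller--Patzt \cite{AMP} and Brown--Chan--Galatius--Payne \cite{BCGP}, whose constructions agree over $\Z$ by \cite{PP}. For the integers we also allow a twist $\eps\in\{0,1\}$ and write
\[
\cH^\eps=\bigoplus_n H_{\bullet-n}(\GL(n,\Z);\St_n\otimes\C\otimes{\det}^\eps).
\]
If $\cH^\eps_{n,i}$ denotes the part of rank $n\geq1$ and degree $i$, then Borel--Serre duality \cite{BS} reads
\begin{equation}\label{equ:BS}
H^{\binom{n+1}2-i}(\SL(n,\Z);\C)\cong\cH^0_{n,i}\oplus\cH^1_{n,i}.
\end{equation}

Our starting point is the following lower bound. Here $T_\C$ denotes the tensor coalgebra with the shuffle product, $t$ has rank and degree $1$, and $s_m$ has rank $m$ and degree $2m$.

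\begin{thm}[{Patzt--Willwacher \cite[Theorem 2]{PW}; see also \cite[Theorem 1]{BPP}}]\label{thm:PW}
For every PID $R\subseteq\C$ the bigraded Hopf algebra $\cH_R\otimes\C$ surjects onto $\Lambda_\C(t)\otimes T_\C(s_3,s_5,\dots)$.
\end{thm}

We replace the odd numbers by sets of odd numbers. Let $S$ run through the non-empty finite subsets of $\{3,5,7,\dots\}$, and put $\|S\|=\sum_{m\in S}(2m-1)$. Define
\[
\cM^0=\Lambda_\C(t)\otimes T_\C(s_S),\qquad \cM^1=\Lambda_\C(t')\otimes T_\C(s'_S),
\]
with the following bigrading.
\[
\begin{array}{c|cccc}
 & t & s_S & t' & s'_S\\ \hline
\text{rank} & 1 & \max S & 2 & 1+\max S\\
\text{degree} & 1 & 1+\|S\| & 3 & 2+\max S+\|S\|
\end{array}
\]
Thus $\cM^0$ has $2^{k-1}$ letters of rank $2k+1$, where Theorem \ref{thm:PW} has one.

\begin{introthm}\label{thm:1}
For every PID $R\subseteq\C$, integration of canonical forms defines a surjective morphism of bigraded Hopf algebras
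\[
\Psi\colon\cH_R\otimes\C\longrightarrow\cM^0.
\]
There is likewise a surjective morphism of bigraded coalgebras $\Psi\colon\cH^1\to\cM^1$.
\end{introthm}

Let $\eta$ and $\sigma_S$ be the primitive elements of the graded dual $(\cH^0)^*$ that correspond to $t$ and $s_S$. They satisfy $\eta^2=0$ and $[\eta,\sigma_S]=0$. Our second result says that the entire algebra $(\cH^0)^*$ has no further relations.

\begin{introthm}\label{thm:2}
\begin{enumerate}[(i)]
\item For $\eps=0,1$ there is a bigraded subspace $W^\eps\subseteq(\cH^\eps)^*$ such that $(\cH^\eps)^*$ is the free product of algebras
\[
(\cH^\eps)^*\cong(\cM^\eps)^*\ast\C\langle W^\eps\rangle.
\]
\item The primitive elements of $(\cH^0)^*$ of rank at least $2$ form a free graded Lie algebra. The $\sigma_S$ are part of a free generating set.
\end{enumerate}
\end{introthm}

The space $W^\eps$ is a sum of generalized Hecke eigenspaces attached to cusp forms. We do not compute it, but we bound the range in which it can contribute.

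\begin{introthm}\label{thm:3}
For $\eps=0,1$ the map $\Psi\colon\cH^\eps_{n,i}\to\cM^\eps_{n,i}$ is an isomorphism if $i\leq2n+4$ or $n\leq11$.
\end{introthm}

By \eqref{equ:BS} this determines $H^{\binom n2-k}(\SL(n,\Z);\Q)$ for all $k\leq n+4$. There are also consequences for the moduli spaces $\mathcal A_g$ of principally polarized abelian varieties and for the graph complex.

\begin{cor}\label{cor:intro}
\begin{enumerate}[(i)]
\item The algebra $\bigoplus_gW_0H^\bullet_c(\mathcal A_g;\R)$ of \cite{BCGP} is free, and the tensor algebra on all canonical forms of compact type injects into it. That is, \cite[Conjecture 1.16]{BCGP} holds.
\item The diagonal $\bigoplus_gW_0H^{2g}_c(\mathcal A_g;\R)$ is the tensor algebra on $\sigma_{\{3\}},\sigma_{\{5\}},\dots$, which answers \cite[Question 1.17]{BCGP}. Moreover $W_0H_c^{2g+k}(\mathcal A_g)=0$ for $1\leq k\leq4$.
\item For $R=\Z$ the surjection of Theorem \ref{thm:PW} is bijective in degrees $i\leq2n+3$. In these degrees the morphism $\Phi$ from graphs to sharblies of \cite[Theorem 1]{PW} is surjective on homology.
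\end{enumerate}
\end{cor}

Let us compare with earlier work. The classes $\sigma_S$ are due to Brown \cite{BrownBord}. Their primitivity, and the injectivity of the symmetric algebra on them, were shown in \cite{BCGP}. Freeness was proved for the singletons $S$ in \cite{BPP,PW}, by way of graph complexes and the motivic Lie algebra. Neither of these enters the proofs of our three theorems.

Franke \cite{Franke08} described the summand of the cohomology on which the Hecke operators act as they do on constants, in terms of compact duals. This summand turns out to be $\cM^\eps$. Its dimensions can therefore in principle be read off from his work, and together with \cite{CL} so can the additive content of Theorem \ref{thm:3} for $n\leq11$. The new point in Theorems \ref{thm:1} and \ref{thm:2} is the coproduct.

The vanishing of $\cH^\eps_{n,i}$ for $i<2n-1$ is the Church--Farb--Putman conjecture, recently proved by Deng \cite{Deng}. Theorem \ref{thm:3} recovers his theorem and computes the next six degrees. Deng's proof also combines Franke's theorems, constant terms along intermediate Levi subgroups and the classification of Chenevier--Lannes, so Section \ref{sec:3} is close to it in strategy.

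Our method is to apply the cobar construction to sharblies. The result computes the homology of the reductive Borel--Serre compactifications; this is a chain level form of a Koszul duality found by Jansen \cite{Jansen}. Brown's Stokes formula for canonical integrals \cite{BrownInv,BrownBord} then becomes a morphism to a small algebra $A$ with $\Tor^A(\C,\C)=\cM^\eps$. Suitable quotients of the cobar construction compute weighted cohomology, and the theorems of Nair \cite{Nair} and Franke \cite{Franke} tell us which Hecke eigenvalues occur in them.

\section{Sharblies and Hecke operators}

From now on all coefficients are complex. We write $[N]=\{1,\dots,N\}$, and $\sgn$ for the sign of the determinant.

\subsection{Recollections}
We follow \cite{AMP} and \cite[Section 2]{PW}. For a free $R$-module $V$, the complex $\Sh(V)$ is spanned in degree $N$ by symbols $x=[v_1,\dots,v_N]$ with $v_j\in V$. A symbol is alternating, is insensitive to the signs of the $v_j$, and vanishes unless the $v_j$ are non-zero and span $V\otimes F$. For $B\subseteq[N]$ let $x_B$ consist of the vectors indexed by $B$, inside their saturated span, and let $x/B$ consist of the images of the other vectors in the quotient. Then
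\[
dx=\sum_j(-1)^{j-1}[v_1,\dots,\hat v_j,\dots,v_N],\qquad \Delta x=\sum_B\mathrm{sh}(B)\,x_B\otimes x/B,
\]
where $\mathrm{sh}(B)$ is the unshuffle sign. With direct sum as the product, $\cB_R=\bigoplus_n\Sh(R^n)_{\GL(n,R)}$ is a dg Hopf algebra with homology $\cH_R\otimes\C$. It is natural for injective ring morphisms.

\subsection{Sharblies with a lattice}
Let $\mathrm{Lat}_n$ be the set of lattices in $\Q^n$ and put
\[
\cL^\eps_n=(\C[\mathrm{Lat}_n]\otimes\Sh(\Q^n)\otimes\sgn^\eps)_{\GL(n,\Q)}=(\Sh(\Q^n)\otimes{\det}^\eps)_{\GL(n,\Z)}.
\]
A lattice induces lattices on subspaces and quotients, so the formula for $\Delta$ makes $\cL^\eps=\bigoplus_n\cL_n^\eps$ a dg coalgebra. For $\eps=1$, subspace and quotient are oriented compatibly with $\Q^n$.

Both $\Sh(\Z^n)$ and $\Sh(\Q^n)$ resolve the Steinberg module \cite{LS}. They consist of projective $\C[\GL(n,\Z)]$-modules, because stabilizers of symbols are finite. Hence $H(\cL^\eps)=\cH^\eps$, and the inclusion $\cB_\Z\to\cL^0$ is a quasi-isomorphism of coalgebras. We usually suppress $\eps$.

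\subsection{The cobar construction}
Let $K=\Cobar(\cL)$ be the free algebra on symbols $\langle x\rangle$ of degree $|x|-1$, linear in $x\in\bigoplus_{n>0}\cL_n$. Its differential is the derivation
\begin{equation}\label{equ:cobar}
\partial\langle x\rangle=\langle dx\rangle+\sum(-1)^{|x'|}\langle x'\rangle\langle x''\rangle,
\end{equation}
where $\sum x'\otimes x''$ is the reduced coproduct. This is the usual cobar construction for the differential $-d$; the sign is immaterial on homology.

A word whose letters have ranks $n_1,\dots,n_r$ has rank $n=\sum n_j$ and \emph{type} $J=\{n_1,n_1+n_2,\dots,n-n_r\}\subseteq[n-1]$. For $I\subseteq[n-1]$ let $K_n^I$ be the quotient of the rank $n$ part $K_n$ by the words whose type is not contained in $I$. Up to a shift, $K_n^\emptyset$ is $\cL_n$, and $K_n^{\{k\}}$ is the cone of $\Delta\colon\cL_n\to\cL_k\otimes\cL_{n-k}$.

\subsection{Hecke operators}
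A word of type $J$ can be represented by a triple: a lattice $L\subset\Q^n$, a flag with dimensions $J$, and a sharbly in each graded piece of the flag. Let $\mathsf T_a$ replace $L$ by the sum of all lattices containing $L$ with index $a$. On $\cL_n$ these are the classical, pairwise commuting, Hecke operators. We collect them in the series $Z_n(s)=\sum_a\mathsf T_aa^{-s}$.

\begin{lemma}\label{lem:hecke}
The $\mathsf T_a$ are well-defined chain maps on $K_n^I$. On words with letters of ranks $n_1,\dots,n_r$ the series $\sum_a\mathsf T_aa^{-s}$ acts as
\[
Z_{n_1}(s)\otimes Z_{n_2}(s-n_1)\otimes\dots\otimes Z_{n_r}(s-n+n_r).
\]
\end{lemma}
\begin{proof}
Let $L$ induce $L_1$ and $L_2$ on a subspace $V_1$ and on $\Q^n/V_1$. Fix $L_1'\supseteq L_1$ and $L_2'\supseteq L_2$. The lattices $L'\supseteq L$ that induce these form a torsor under $\mathrm{Hom}(L_2'/L_2,V_1/L_1')$, which has order $[L_2':L_2]^{\dim V_1}$. By induction on $r$ this gives the formula, and the formula shows independence of the representing triple. The differential can be computed on triples without changing $L$, so it commutes with $\mathsf T_a$.
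\end{proof}

\section{The map $\Psi$}

The next two lemmas are versions of results of Brown \cite{BrownInv,BrownBord}; the Euler form was used in this context in \cite{BHP}. We give proofs because we need arbitrary complex sharblies.

\subsection{Canonical forms on corners}
Let $\KK$ be $\R$ or $\C$. A positive definite Hermitian matrix over $\KK$ is uniquely $X=Ua^2U^*$, with $U$ upper unitriangular and $a$ positive diagonal. Modulo scalars it has the coordinates $U$ and $y_k=a_{k+1}/a_k$. Allowing $y_k\in[0,\infty)$ gives a manifold with corners $C_n(\KK)$. Taking diagonal blocks of $U$ and $a$ defines maps $q_k\colon C_n\to C_k\times C_{n-k}$.

For odd $m\geq3$ put
\[
\omega_m=\tr\big((dX\,X^{-1})^{2m-1}\big).
\]
This form is closed and $\GL(n,\KK)$-invariant, it descends modulo scalars, and it vanishes for $m>n$ \cite{BrownInv}. Let $\omega_S$ be the product of the $\omega_m$, $m\in S$, in increasing order, with $\omega_\emptyset=1$. For $\KK=\R$ let $\eu_n$ be the invariant Euler form of the homogeneous bundle with fibre $\R^n$. It has degree $n$, transforms by $\sgn$, and is zero for odd $n$.

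We will use the classical computation of the cohomology of $\mathrm{SU}(n)/\mathrm{SO}(n)$, see \cite{Borel}. It says that the $\SL(n,\R)$-invariant forms on the symmetric space $X_n=\SL(n,\R)/\mathrm{SO}(n)$ have the basis
\begin{equation}\label{equ:basis}
\omega_S\quad\text{and, if $n$ is even,}\quad\eu_n\wedge\omega_S,\qquad S\subseteq\{3,5,\dots\}\cap[n].
\end{equation}

\begin{lemma}\label{lem:forms}
The forms $\omega_m$ and $\eu_n$ extend smoothly to $C_n$. On $\{y_k=0\}$ they restrict to $q_k^*(\omega_m\otimes1+1\otimes\omega_m)$ and $q_k^*(\eu_k\otimes\eu_{n-k})$.
\end{lemma}
\begin{proof}
Conjugating $dX\,X^{-1}$ by $Ua$ gives
\[
\theta=2a^{-1}da+\gamma+\gamma^*,\qquad\gamma_{ij}=y_i\cdots y_{j-1}(U^{-1}dU)_{ij}\quad(i<j),
\]
with $\gamma$ strictly upper triangular. So the coefficients of $\omega_m$ are Laurent polynomials in $y$. Expand the trace as a sum over closed paths of indices, and fix $k$.

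The paths that stay in $[k]$, or in its complement, add up to $q_k^*(\omega_m\otimes1+1\otimes\omega_m)$, which does not involve $y_k$. Any other path has at least two factors divisible by $y_k$, while $dy_k/y_k$ can occur only once. Its contribution is thus divisible by $y_k$. This proves the claims on $\omega_m$.

In the orthonormal frame $Ua$ the invariant connection has the matrix $\frac12(\gamma-\gamma^*)$. This is smooth on $C_n(\R)$ and block diagonal on $\{y_k=0\}$. The claims on $\eu_n$ follow from the multiplicativity of the Pfaffian.
\end{proof}

\subsection{Permutohedra}
Let $\Pi_N$ be the permutohedral compactification of $\{(t_1,\dots,t_N)\in\R_{>0}^N\}/\R_{>0}$. It has a chart $[0,\infty)^{N-1}$ for every ordering of $[N]$. For the standard ordering the coordinates are $u_i=t_{i+1}/t_i$. The facets are the products $\Pi_B\times\Pi_{[N]\setminus B}$ for $\emptyset\neq B\subsetneq[N]$, on which the $t_i$ with $i\in B$ dominate the others.

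We orient $\Pi_N$ so that the scaling direction followed by $\Pi_N$ gives the standard orientation of $\R^N_{>0}$. In logarithmic coordinates the indicator vector of $B$ points outwards at the facet of $B$, whence
\begin{equation}\label{equ:facets}
\partial\Pi_N=\sum_B(-1)^{|B|}\,\mathrm{sh}(B)\;\Pi_B\times\Pi_{[N]\setminus B}.
\end{equation}
The link between this formula and the cobar construction goes back to Milgram \cite{Milgram}.

For a tuple $x=(v_1,\dots,v_N)$ spanning $\KK^n$, define $f_x(t)=\sum_it_i^2v_iv_i^*$.

\begin{lemma}\label{lem:f}
On each chart of $\Pi_N$, and in a suitable basis chosen among the $v_i$, the map $f_x$ extends smoothly with values in $C_n(\KK)$. Let the facet of $B$ meet the chart, and let $k$ be the rank of $x_B$.
\begin{enumerate}[(i)]
\item If $k=n$, then $f_x=f_{x_B}\circ\mathrm{pr}_1$ on this facet.
\item If $0<k<n$, then the facet maps to $\{y_k=0\}$, and there $q_k\circ f_x=f_{x_B}\times f_{x/B}$.
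\end{enumerate}
\end{lemma}
\begin{proof}
We treat the standard chart. Let $v_{i_1},\dots,v_{i_n}$ be the vectors that are not in the span of their predecessors, and use them as a basis. The $j$-th coordinate of $v_i$ then vanishes for $i<i_j$. Hence
\[
X=f_x(t)=Y\cdot\mathrm{diag}(t_{i_1}^2,\dots,t_{i_n}^2),
\]
with $Y$ polynomial in $u$. Since $X\geq\mathrm{diag}(t_{i_j}^2)$, all principal minors of $Y$ are at least $1$. Thus $Y=UY'$, where $U$ is upper unitriangular, $Y'$ is lower triangular with positive diagonal, and both are smooth on the whole chart. Comparing with $X=Ua^2U^*$ we find the smooth functions
\[
y_j=(Y'_{j+1,j+1}/Y'_{jj})^{1/2}\,u_{i_j}\cdots u_{i_{j+1}-1}.
\]

The facet of $B=[b]$ is $\{u_b=0\}$. Near an interior point of it we have $X=f_{x_B}+u_b^2X'$, with $X'$ independent of $u_b$. This gives (i). In case (ii) we have $i_k\leq b<i_{k+1}$, so $y_k=0$ on the facet. The two components of $q_k(X)$ are $X_{11}-X_{12}X_{22}^{-1}X_{21}=f_{x_B}+O(u_b^2)$ and $X_{22}=f_{x/B}$. This gives (ii).
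\end{proof}

Now let all $v_i$ be non-zero. If $k=n$ and $|B|\leq N-2$, then $f_x$ has nowhere maximal rank on the facet of $B$. The same holds for $q_k\circ f_x$ if $k<n$ and $x/B$ contains a zero vector. The remaining facets in \eqref{equ:facets} correspond, with their signs, to the terms of \eqref{equ:cobar}. We record this as follows.
\begin{equation}\label{equ:stokes}
\parbox{0.85\textwidth}{For forms whose restrictions to the faces $\{y_k=0\}$ are pulled back along $q_k$, integration over $f_x(\partial\Pi_N)$ is integration over $\partial\langle x\rangle$.}
\end{equation}

\subsection{The algebra $A$}
Let $\xi_m$, for odd $m\geq3$, be exterior generators of degree $2m-1$ and rank $0$, with ordered products $\xi_S$. Define two subalgebras of $\C[z]\otimes\Lambda(\xi_3,\xi_5,\dots)$ by
\[
A^0=\mathrm{span}\{z^n\xi_S\mid S\subseteq[n]\},\qquad A^1=\mathrm{span}\{z^{n/2}\xi_S\mid n\text{ even},\ S\subseteq[n]\},
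\]
where $S$ may be empty. In $A^0$ the variable $z$ has rank $1$ and degree $0$. In $A^1$ it has rank $2$ and degree $2$. By \eqref{equ:basis}, the rank $n$ part $A^\eps_n$ is dual to the space of forms on $X_n$ that transform by $\sgn^\eps$ under $\GL(n,\R)$.

As $A$ is commutative, its bar construction $\BarC(A)$ is a dg Hopf algebra under shuffle and deconcatenation.

\begin{lemma}\label{lem:tor}
There is an isomorphism of bigraded Hopf algebras $H(\BarC(A^\eps))\cong\cM^\eps$.
\end{lemma}
\begin{proof}
For $S\neq\emptyset$ let $a_S$ be the monomial $z^j\xi_S\in A$ with $j$ minimal, and let $V$ be the span of the $a_S$. Then $A$ is free over $\C[z]$ on $1$ and the $a_S$, and every product $a_Sa_{S'}$ lies in $z^2A$. So $\bar A=A/zA$ is the square-zero extension $\C\oplus V$, and $A/z^2A\cong\C[z]/(z^2)\otimes\bar A$.

We abbreviate $\Tor^A=\Tor^A(\C,\C)$ and use the letters of $\cM^0$ for both values of $\eps$. Then $\Tor^{\bar A}=T_\C(s_S)$, where $s_S$ is the suspension of $a_S$. Reduction modulo $z^2$ gives a morphism of Hopf algebras
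\[
\Tor^A\longrightarrow\Tor^{\C[z]/(z^2)}\otimes\Tor^{\bar A}=T_\C(t)\otimes T_\C(s_S).
\]
The projection $A\to\C[z]/(z^2)$ factors through $\C[z]$. Hence the image lies in $\Lambda_\C(t)\otimes T_\C(s_S)=\cM$.

We finish with a standard change of rings argument. Let $\fm$ be the augmentation ideal of $A$. The element $z$ is a non-zero-divisor on $A$ and on $\fm$, and $\fm/z\fm=\C z\oplus V$ is a trivial $\bar A$-module. Therefore
\[
\Tor^A_{p+1}\cong\Tor_p^A(\C,\fm)\cong\Tor_p^{\bar A}(\C,\fm/z\fm)\cong\Tor_p^{\bar A}\otimes(\C z\oplus V).
\]
It follows that $\Tor^A$ and $\cM$ have the same finite dimension in each bidegree, and that $\Tor^A\to\Tor^{\bar A}$ is onto. The image of $\Tor^A$ in $\cM$ is a subalgebra that contains $t$ and surjects onto $\cM/t\cM$. It is thus all of $\cM$.
\end{proof}

\subsection{Definition of $\Psi$}
Consider the closed $A_n^\eps$-valued forms
\[
\Theta_n^0=\sum_S\omega_S\otimes z^n\xi_S,\qquad\Theta^1_n=\sum_S(\eu_n\wedge\omega_S)\otimes z^{n/2}\xi_S,
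\]
where $\Theta^1_n=0$ for odd $n$. Set
\[
\tau\langle x\rangle=\int_{\Pi_N}f_x^*\Theta_n
\]
if $x$ consists of non-zero spanning vectors, and $\tau\langle x\rangle=0$ otherwise. The integrand is smooth by Lemmas \ref{lem:forms} and \ref{lem:f}. The integral is alternating in the $v_i$, independent of their signs, and transforms by $\sgn^\eps$ under the general linear group. So $\tau$ is defined on $\cB_\C$ for $\eps=0$. Ignoring the lattice, it is defined on $\cL^\eps$ for both $\eps$.

\begin{prop}\label{prop:tau}
The map $\tau$ extends to morphisms of dg algebras $\Cobar(\cB_\C)\to A^0$ and $K\to A^\eps$. The adjoint morphism of dg coalgebras $\cB_\C\to\BarC(A^0)$ is a morphism of Hopf algebras.
\end{prop}
\begin{proof}
Multiply $A$-valued forms by the rule $(\alpha\otimes a)(\beta\otimes b)=(\alpha\wedge\beta)\otimes ab$. Then $\Theta_n^0=z^n\prod_m(1+\omega_m\otimes\xi_m)$, with commuting factors. By Lemma \ref{lem:forms} the form $\Theta_n$ restricts on $\{y_k=0\}$ to $q_k^*(\Theta_k\cdot\Theta_{n-k})$, for both $\eps$. Now \eqref{equ:stokes} and the theorems of Stokes and Fubini give $\tau\partial\langle x\rangle=0$.

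Two coalgebra morphisms into $\BarC(A^0)$ agree once their projections to words of length one agree. So multiplicativity amounts to $\tau\langle xx'\rangle=0$ for sharblies $x,x'$ of lengths $N,N'>0$. The matrix $f_{xx'}$ is block diagonal. Hence $f_{xx'}^*\Theta$ is pulled back from the interior of $\Pi_N\times\Pi_{N'}$, whose dimension is smaller than that of $\Pi_{N+N'}$. The integral therefore vanishes.
\end{proof}

We define $\Psi$ to be the map induced on homology by $\cB_R\to\cB_\C\to\BarC(A^0)$, or by $\cL^\eps\to\BarC(A^\eps)$, followed by the isomorphism of Lemma \ref{lem:tor}. The two definitions agree on $\cH^0$. Up to sign, $\sigma_S$ is the functional $x\mapsto\int f_x^*\omega_S$ on sharblies of rank $\max S$.

\section{Comparison with the reductive Borel--Serre compactification}

\subsection{A de Rham complex}
Put $\Gamma=\GL(n,\Z)$. The Borel--Serre bordification $\bar X_n$ \cite{BS} is the union of the $\GL(n,\Q)$-translates of $C_n(\R)$. For a rational sharbly $x$, Lemma \ref{lem:f} thus gives a smooth map $f_x\colon\Pi_N\to\bar X_n$.

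Let $J\subseteq[n-1]$ correspond to the composition $(n_1,\dots,n_r)$. The standard flag with dimensions $J$ has a closed face $\partial_J\bar X_n$. Dividing it by the unipotent radical $N_J(\R)$ gives
\[
q_J\colon\partial_J\bar X_n\longrightarrow\bar X_J:=\bar X_{n_1}\times\dots\times\bar X_{n_r}.
\]
Collapsing the fibres of these maps in $\Gamma\backslash\bar X_n$ produces the reductive Borel--Serre compactification $Y_n$, with one stratum for each $J$. Let $Y_n^I$ be the open union of the strata with $J\subseteq I$.

Let $E_n^I$ be the complex of smooth forms $\phi$ on $\bar X_n$ with the following properties:
\begin{itemize}
\item $\phi$ transforms by $\det^\eps$ under $\Gamma$;
\item for each $J$, the pullback of $\phi$ to $\partial_J\bar X_n$ is $q_J^*\phi_J$ for a form $\phi_J$ on $\bar X_J$;
\item $\phi_J=0$ unless $J\subseteq I$.
\end{itemize}

\begin{lemma}\label{lem:deRham}
The complex $E_n^I$ computes $H_c^\bullet(Y_n^I;\det^\eps)$.
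\end{lemma}
\begin{proof}
The conditions define a complex of sheaves on $Y_n$. A point of the stratum $J$ has a basis of neighbourhoods whose preimages in $\Gamma\backslash\bar X_n$ are quotients by finite groups of
\[
N_J(\Z)\backslash N_J(\R)\times O\times[0,b)^J,
\]
with $O$ a ball; see \cite[Section 1.3]{Nair}. Functions on the last two factors provide partitions of unity, so the sheaves are fine.

Scaling the last factor to zero preserves all faces and commutes with the actions of their unipotent radicals. The associated homotopy operator therefore preserves our conditions. It contracts the local sections to the equivariant forms on $O$ if $J\subseteq I$, and to zero otherwise. So we have a fine resolution of the extension by zero of the coefficient sheaf on $Y_n^I$.
\end{proof}

\subsection{Integration}
We pair $\phi\in E_n^I$ with a word $\langle x_1\rangle\cdots\langle x_r\rangle$ of type $J$, written with standard lattices, by integrating $\phi_J$ over $f_{x_1}\times\dots\times f_{x_r}$.

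\begin{prop}\label{prop:comparison}
This pairing defines a Hecke equivariant quasi-isomorphism $E_n^I\to(K_n^I)^*$.
\end{prop}
\begin{proof}
It is a chain map by \eqref{equ:stokes}. For $L=g\Z^n$ put $\phi_L=\sgn(g)^\eps g_*\phi$. The value of $\phi$ on a triple with lattice $L$ is computed from $\phi_L$ on the face of the flag. Hence the transpose of $\mathsf T_a$ is the Hecke operator $\phi\mapsto\sum_{[L:\Z^n]=a}\phi_L$.

First let $I=\emptyset$. The case $n=1$ is clear, so let $n\geq2$. Our map is obtained by taking twisted $\Gamma$-invariants in the integration map
\[
\Omega^{\bullet}(\bar X_n,\partial\bar X_n)\longrightarrow\Sh_{\bullet+1}(\Q^n)^*.
\]
Both sides consist of $\Gamma$-acyclic modules: the left by properness of the action, the right because it is dual to a complex of projectives. By \cite{BS}, the space $\bar X_n$ is contractible, and the cover of its boundary by closed faces identifies the boundary with the Tits building up to homotopy. So both sides have cohomology $\St_n^*$, in degree $n-1$.

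If $x$ is a basis, then $f_x$ maps the facet of $B$ into the closed face of the span of $x_B$. On the nerves of the two covers it therefore induces the inclusion of the apartment of $x$. Apartment classes generate $\St_n$, so the displayed map is a quasi-isomorphism. By acyclicity it remains one on invariants.

In general, for $J\subseteq I$ let $K^{J,I}\subseteq K_n^I$ be spanned by the words whose type contains $J$. Let $E^{J,I}$ be the analogue of $E_n^I$ on $\bar X_J$. Lemma \ref{lem:deRham} applies to it with the same proof. For $k\in I\setminus J$ the sequence
\[
E^{J,I\setminus\{k\}}\longrightarrow E^{J,I}\longrightarrow E^{J\cup\{k\},I}
\]
resolves the short exact sequence of sheaves of an open-closed decomposition. It maps to the dual of
\[
0\longrightarrow K^{J\cup\{k\},I}\longrightarrow K^{J,I}\longrightarrow K^{J,I\setminus\{k\}}\longrightarrow0.
\]
By the five lemma and induction on $|I\setminus J|$ we are reduced to $J=I$. That case follows from $I=\emptyset$ and the K\"unneth theorem.
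\end{proof}

\begin{cor}\label{cor:onto}
The map $\tau\colon H(K_n)\to A_n$ is surjective.
\end{cor}
\begin{proof}
By Lemma \ref{lem:forms}, the forms \eqref{equ:basis} lie in $E_n^{[n-1]}$ for the appropriate twist. The dual of $\tau$ sends an invariant form $\phi$ to its class in this complex. Suppose that $\phi=d\beta$ there. The form $\ast\bar\phi$ is invariant, hence closed and a combination of the forms \eqref{equ:basis}. On every boundary face $\beta\wedge\ast\bar\phi$ is pulled back from a space of smaller dimension. Stokes' theorem on $\SL(n,\Z)\backslash\bar X_n$ gives $\int\phi\wedge\ast\bar\phi=0$, so $\phi=0$.
\end{proof}

\section{Automorphic preliminaries}

All automorphic forms are on general linear groups over $\Q$ and are right invariant under $\GL(n,\hat\Z)$. We allow polynomial dependence on $\log|\det|$. We regard spaces of such forms as $(\mathfrak{gl}_n,\mathrm O(n))$-modules, and $\Ind$ denotes normalized parabolic induction.

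\subsection{Cuspidal supports}\label{sec:supports}
Let $\pi$ be a cuspidal representation of $\GL(m)$ of level one, not necessarily unitary. We call $m$ its \emph{rank}, and the entries of its infinitesimal character its \emph{weights}. Assume that the weights are distinct real numbers with integer differences, and let $\mu(\pi)$ be their mean. Then $\pi=\pi^u|\det|^{\mu(\pi)}$, where $\pi^u$ has trivial central character. In rank one $\pi^u$ is trivial, and we call $\pi$ a \emph{character}.

By Clozel's purity lemma \cite[Lemme 4.9]{Clozel}, the representation $\pi^u_\infty$ is induced from $\lfloor m/2\rfloor$ discrete series $D_e$ of $\GL(2,\R)$ with weights $\pm e$, together with a character of weight $0$ if $m$ is odd.

A \emph{support} is a finite set $c$ of such representations, all of whose weights are distinct and differ by integers. Its rank is the sum of their ranks. Let $\cF_c$ be the space of automorphic forms with cuspidal support $c$. Let $\cC_n$ be the set of supports whose weights are exactly
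\[
\rho=\big(\tfrac{n-1}2,\tfrac{n-3}2,\dots,\tfrac{1-n}2\big).
\]
The automorphic forms with generalized infinitesimal character $\rho$ decompose as $\bigoplus_{c\in\cC_n}\cF_c$; see \cite[Chapter III]{MWbook} and \cite[Theorem 1.4]{FS}. We write $\one_n\in\cC_n$ for the support that consists of characters.

On automorphic forms, let $\mathsf T_a$ act by summing over sublattices of index $a$. This is adjoint to summing over superlattices. The generalized eigenvalues on $\cF_c$ are given by
\[
\sum_a\mathsf T_aa^{-s}=Z_c(s):=\prod_{\pi\in c}L(s-\tfrac{n-1}2,\pi),
\]
and they determine $c$ by \cite[Theorem 4.4]{JS}. The series $Z_{\one_n}(s)=\prod_{j=0}^{n-1}\zeta(s-j)$ counts the lattices containing a given one.

For $c'\in\cC_k$ and $c''\in\cC_{n-k}$ we define a product by placing the weights of $c'$ above those of $c''$:
\begin{equation}\label{equ:concat}
c'c''=c'|\det|^{(n-k)/2}\cup c''|\det|^{-k/2},\qquad Z_{c'c''}(s)=Z_{c'}(s)Z_{c''}(s-k).
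\end{equation}
This makes $\bigsqcup_n\cC_n$ a free monoid. Indeed, the factorization of $c$ is found by cutting at every $k$ for which the $k$ largest weights are the weights of a subset of $c$.

\subsection{Links and Eisenstein series}
Let $o=(\pi_1,\dots,\pi_r)$ be an ordering of a support $c$. For $\phi\in\cF_c$ let $\phi_o$ be the component of its constant term in $\Ind(\pi_1\otimes\dots\otimes\pi_r\otimes\C[\log])$. Here $\C[\log]$ denotes the polynomials in the functions $\log|\det|$ of the blocks.

A \emph{link} is a pair $\{\pi,\pi|\det|^{-1}\}\subseteq c$. It is \emph{reversed} in $o$ if $\pi|\det|^{-1}$ comes first. A set $\psi$ of links divides $c$ into connected components, which we call its \emph{segments}. By M\oe glin--Waldspurger \cite{MW}, segments are exactly the cuspidal supports of twists of the discrete spectrum. A segment $\delta$ supports a unique such representation, again denoted by $\delta$. Its only non-zero cuspidal component belongs to the ordering in which all links are reversed.

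List the segments $\delta_1,\dots,\delta_p$ of $\psi$ by decreasing mean weight $\mu(\delta_j)$, breaking ties by the largest weight, and put
\[
\cI_\psi=\Ind(\delta_1\otimes\dots\otimes\delta_p\otimes\C[\log]).
\]
Listing each segment increasingly gives an ordering $o(\psi)$ of $c$. Its reversed links are exactly those in $\psi$. The constant term $F\mapsto F_{o(\psi)}$ is injective on $\cI_\psi$.

Let $f_\nu$ be a flat section of $\Ind(\bigotimes_j\delta_j|\det|^{\nu_j})$, and let $P$ be a differential operator in $\nu$ with constant coefficients. The elements $Pf_\nu|_{\nu=0}$ span $\cI_\psi$. Send such an element to the constant Laurent coefficient of the derivative $PE(f_\nu)$ of the Eisenstein series, taken along a fixed generic line through $0$. This defines a linear map $\Eis_\psi\colon\cI_\psi\to\cF_c$.

\begin{thm}[{Franke \cite[Theorem 14]{Franke}}]\label{thm:Franke}
The images of the maps $\Eis_\psi$ span $\cF_c$.
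\end{thm}

In more detail, Franke filters $\cF_c$ so that these maps yield the graded pieces. His inducing data are the discrete representations of Levi subgroups with exponent in the closed positive chamber, up to permutation. By \cite{MW}, those with support $c$ are indexed by the sets $\psi$.

For a set $U$ of links we define the submodule
\[
\cF_c^U=\{\phi\in\cF_c\mid\phi_o=0\text{ unless all links in $U$ are reversed in }o\}.
\]

\begin{lemma}\label{lem:triangular}
\begin{enumerate}[(i)]
\item If $\phi=\sum_\psi\Eis_\psi(F_\psi)$, and $\psi$ is minimal with $F_\psi\neq0$, then $\phi_{o(\psi)}=(F_\psi)_{o(\psi)}\neq0$.
\item As a vector space, $\cF_c^U=\bigoplus_{\psi\supseteq U}\Eis_\psi(\cI_\psi)$.
\item The map $\Eis_\psi$ induces a module isomorphism $\cI_\psi\cong\cF_c^\psi/\sum_{\psi'\supsetneq\psi}\cF_c^{\psi'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the constant term formula \cite[II.1.7]{MWbook}, the cuspidal components of $E(f_\nu)$ are indexed by the shuffles of the increasingly ordered segments. The trivial shuffle contributes the constant term of $f_\nu$. Different shuffles give different orderings, since the members of $c$ are distinct. Thus
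\[
\Eis_\psi(F)\in\cF_c^\psi,\qquad\Eis_\psi(F)_{o(\psi)}=F_{o(\psi)}.
\]
In particular $\Eis_{\psi'}(F)_{o(\psi)}=0$ unless $\psi'\subseteq\psi$. This proves (i), and shows that the sum in (ii) is direct. If $\phi\in\cF_c^U$, then by (i) every minimal $\psi$ occurring in $\phi$ contains $U$. With Theorem \ref{thm:Franke} this gives (ii). In (iii) the inverse is induced by the module map $\phi\mapsto\phi_{o(\psi)}$.
\end{proof}

\subsection{Weighted cohomology}
For a $(\mathfrak{gl}_n,\mathrm O(n))$-module $V$ put
\[
h_i^\eps(V)=H^{\binom{n+1}2-i}(\mathfrak{gl}_n,\mathrm O(n);V\otimes\sgn^{\eps+n-1}).
\]
Let $c\in\cC_n$. We say that an ordering of $c$ \emph{breaks at $k$} if some initial part of it carries exactly the $k$ largest weights. Let $\cF_c(I)$ consist of the $\phi\in\cF_c$ with $\phi_o=0$ whenever $o$ breaks at some $k\in I$.

\begin{prop}\label{prop:weighted}
There is a Hecke equivariant isomorphism
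\[
H_{i-1}(K_n^I)\cong\bigoplus_{c\in\cC_n}h_i^\eps(\cF_c(I)).
\]
\end{prop}
\begin{proof}
We use three published results, in the notation of \cite{Nair}. Let $\alpha_k$ be the simple roots and let $p$ be a rational weight.
\begin{enumerate}[(a)]
\item The weighted complex with profile $\overline p$ on the reductive Borel--Serre compactification has, on the stratum $J$, as stalk cohomology the part of $H^\bullet(\mathfrak n_J)$ with weights $>p$. Its cohomology is Poincar\'e dual to that for the profile $\underline{-2\rho-p}$ \cite{GHM}.
\item The latter is the relative Lie algebra cohomology of Franke's weighted space $S_{\lambda+\log}$, where $\lambda=\rho+p$ \cite[Corollary A]{Nair}.
\item If $\lambda$ is dominant, this cohomology is computed by the automorphic forms in $S_{\lambda+\log}$ with generalized infinitesimal character $\rho$. An automorphic form lies in $S_{\lambda+\log}$ if and only if its cuspidal exponents along each standard parabolic are $\leq\lambda$ on the fundamental coweights of that parabolic \cite[Theorems 14--16]{Franke}.
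\end{enumerate}
These isomorphisms come from inclusions of complexes of forms and from integration. They are natural in the arithmetic group, hence compatible with Hecke correspondences, with duality exchanging an operator and its adjoint. We apply them to a neat normal subgroup of $\Gamma$ and take twisted invariants. The orientation character of $X_n$ is $\sgn^{n-1}$.

Choose
\[
p=-\tfrac15\sum_{k\in I}\alpha_k+\tfrac15\sum_{k\notin I}\alpha_k.
\]
The weights of $H^\bullet(\mathfrak n_J)$ are $-\sum_{k\in J}a_k\alpha_k$ with integers $a_k\geq0$, and weight zero occurs only in $H^0$. Such a weight is $>p$ exactly if it is zero and $J\subseteq I$. So the complex in (a) is the extension by zero of the constant sheaf on $Y_n^I$. By Lemma \ref{lem:deRham} and Proposition \ref{prop:comparison}, the dual of its cohomology is $H(K_n^I)$.

The weight $\lambda=\rho+p$ is dominant. If an ordering $o$ has an initial part of rank $k$, then the value of its exponent on the $k$-th fundamental coweight is the sum of the weights in that part. This is smaller than the value of $\rho$ by a non-negative integer, which is zero exactly if $o$ breaks at $k$. So the condition in (c) is the one defining $\cF_c(I)$. Finally, passing from $\mathfrak{sl}_n$ to $\mathfrak{gl}_n$ while adjoining $\C[\log|\det|]$ does not change the cohomology.
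\end{proof}

We write $H(K_n^I)_c$ for the generalized eigenspace belonging to $c$. For $I=\emptyset$ we obtain $\cH_n=\bigoplus_{c\in\cC_n}\cH_c$. By Lemma \ref{lem:hecke} and \eqref{equ:concat},
\begin{equation}\label{equ:graded}
\Delta\cH_c\subseteq\bigoplus_{c=c'c''}\cH_{c'}\otimes\cH_{c''}.
\end{equation}

\begin{lemma}\label{lem:two cases}
\begin{enumerate}[(i)]
\item Number the links of $\one_n$ by $[n-1]$, starting from the top. Then $\cF_{\one_n}(I)=\cF^I_{\one_n}$.
\item Let $c=c'c''$ with $c'\in\cC_k$ and $0<k<n$. If no link joins the two factors, then $\cF_c(\{k\})=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
An ordering of $\one_n$ that reverses the $k$-th link does not break at $k$. Hence $\cF^I_{\one_n}\subseteq\cF_{\one_n}(I)$. Conversely $o(\psi)$ breaks at every $k\notin\psi$, so Lemma \ref{lem:triangular} gives the other inclusion. In (ii) every segment lies in one of the factors. So every $o(\psi)$ breaks at $k$, and Lemma \ref{lem:triangular}(i) applies.
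\end{proof}

\section{Proof of Theorem \ref{thm:1}}

\begin{prop}\label{prop:trivial}
The map $\Psi$ vanishes on $\cH^\eps_c$ for $c\neq\one_n$, and restricts to an isomorphism $\cH^\eps_{\one_n}\to\cM^\eps_n$.
\end{prop}
\begin{proof}
In rank $n$ the morphism $\tau$ factors as
\[
K_n\longrightarrow\Cobar(\BarC(A))_n\xrightarrow{\ \sim\ }A_n.
\]
The first arrow ignores lattices. It is therefore Hecke equivariant if $\sum\mathsf T_aa^{-s}$ acts on the target by the scalar $Z_{\one_n}(s)$. The same holds for $\cL_n\to\BarC(A)_n$, which proves the vanishing statement.

By Corollary \ref{cor:onto} the map $H(K_n)_{\one_n}\to A_n$ is onto. By Lemmas \ref{lem:two cases} and \ref{lem:triangular} we have $\cF_{\one_n}([n-1])=\C[\log|\det|]$. So Proposition \ref{prop:weighted} identifies $H_j(K_n)_{\one_n}$ with the invariant forms on $X_n$ of degree $\dim X_n-j$ and twist $\sgn^{\eps+n-1}$. By the Hodge star, this space has the same dimension as the degree $j$ part of $A_n$. Hence
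\begin{equation}\label{equ:total}
H(K_n)_{\one_n}\xrightarrow{\ \cong\ }H(\Cobar(\BarC(A))_n).
\end{equation}

We now induct on $n$. Filter both cobar constructions by word length. All homology groups involved are finite dimensional, so passing to the generalized eigenspace of $\one_n$ preserves the long exact sequences. By Lemma \ref{lem:hecke} and \eqref{equ:concat}, this eigenspace in $\cH_{n_1}\otimes\dots\otimes\cH_{n_r}$ is $\cH_{\one_{n_1}}\otimes\dots\otimes\cH_{\one_{n_r}}$. For $r\geq2$ it maps isomorphically to $\cM_{n_1}\otimes\dots\otimes\cM_{n_r}$ by induction. So we have an isomorphism for the subcomplexes of words of length at least two. By \eqref{equ:total} and the five lemma we also have one for the quotients, which is the claim.
\end{proof}

This proves Theorem \ref{thm:1} for $\cH^0$ and $\cH^1$. For a PID $R\subseteq\C$, the morphism $\cB_\Z\to\BarC(A^0)$ factors through $\cB_R$. Thus $\Psi\colon\cH_R\otimes\C\to\cM^0$ is surjective as well. It is a morphism of Hopf algebras by Proposition \ref{prop:tau}.\hfill\qed

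\section{Proof of Theorem \ref{thm:2}}

\subsection{The free product}
Let $W$ be the sum of the $\cH_c^*$ over the indecomposable $c\in\cC_n$ with $n\geq2$. Every $c\in\bigsqcup_n\cC_n$ is uniquely a product
\begin{equation}\label{equ:factor}
c=\one_{a_0}\,c_1\,\one_{a_1}\cdots c_r\,\one_{a_r},
\end{equation}
with $a_j\geq0$ and with $c_j$ indecomposable of rank at least $2$.

Suppose that a link $\{\pi,\pi|\det|^{-1}\}$ joins the factors of a product $c'c''$. Then every weight of $\pi$ lies above the cut, and lies below it after subtracting $1$. So $\pi$ is a character, $c'$ ends in $\one_1$, and $c''$ begins with $\one_1$. Consequently no link joins two different factors of \eqref{equ:factor}.

If no link joins $c'\in\cC_k$ and $c''$, then $H(K_n^{\{k\}})_{c'c''}=0$ by Proposition \ref{prop:weighted} and Lemma \ref{lem:two cases}(ii). Since $K_n^{\{k\}}$ is the cone of the coproduct, this says that $\Delta\colon\cH_{c'c''}\to\cH_{c'}\otimes\cH_{c''}$ is bijective. Dualize and iterate, using \eqref{equ:graded} and Proposition \ref{prop:trivial}. We find that multiplication is an isomorphism
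\[
\cM_{a_0}^*\otimes\cH_{c_1}^*\otimes\cM^*_{a_1}\otimes\dots\otimes\cH_{c_r}^*\otimes\cM^*_{a_r}\xrightarrow{\ \cong\ }\cH_c^*.
\]
The sum of the left-hand sides over all $c$ is $\bigoplus_r\cM^*\otimes(W\otimes\cM^*)^{\otimes r}=\cM^*\ast\C\langle W\rangle$. This proves (i).

\subsection{The Lie algebra of primitives}
Let $\eps=0$. By the Milnor--Moore theorem, $\cU=(\cH^0)^*$ is the enveloping algebra of its primitives $\C\eta\oplus\fg$, where $\fg$ is the ideal of those of rank at least $2$. We have $\cU\otimes_{U\fg}\C=\Lambda(\eta)$, so Shapiro's lemma gives
\[
H_2(\fg)=\Tor_2^{\cU}(\C,\Lambda(\eta)).
\]

By (i) we have $\cU=\cU_1\ast\cU_2$, with $\cU_1=\Lambda(\eta)\otimes\C\langle\sigma_S\rangle$ and $\cU_2=\C\langle W\rangle$. A free product is free over each factor, and its augmentation ideal is the direct sum of the modules induced from the two augmentation ideals. Hence
\[
H_2(\fg)=\Tor_2^{\cU_1}(\C,\Lambda(\eta))\oplus\Tor_2^{\cU_2}(\C,\Lambda(\eta)).
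\]
The first summand equals $\Tor_2^{\C\langle\sigma_S\rangle}(\C,\C)$. Both summands vanish, because free algebras have global dimension one.

A positively graded Lie algebra with $H_2=0$ is free on any homogeneous lift of a basis of its abelianization. The retraction $\cU\to\C\langle\sigma_S\rangle$ that kills $\eta$ and $W$ shows that the $\sigma_S$ are linearly independent in $\fg/[\fg,\fg]$. This proves (ii).\hfill\qed

\section{Proof of Theorem \ref{thm:3}}\label{sec:3}

Fix $c\in\cC_n$ with $c\neq\one_n$. By Proposition \ref{prop:trivial} we have to show that $n\geq12$, and that $h_i^\eps(\cF_c)=0$ for $i\leq2n+4$.

\subsection{Cusp forms of small weight}
Let $c^+\neq\emptyset$ be the set of members of $c$ of rank at least $2$. For $\pi\in c^+$ let $m_\pi$ be the rank, and let $w_\pi$ be the difference of the largest and the smallest weight. Write $L^*$ for completed $L$-functions. Put $\beta_\pi=1$ if $L^*(\frac12,\pi^u)=0$, and $\beta_\pi=0$ otherwise.

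\begin{thm}[{Chenevier--Lannes \cite[Theorem F]{CL}}]\label{thm:CL}
If $w_\pi\leq22$, then $(m_\pi,w_\pi)$ is one of
\[
(2,11),\ (2,15),\ (2,17),\ (2,19),\ (2,21),\ (3,22),\ (4,19),\ (4,21).
\]
In the first case $\pi^u$ is generated by the discriminant modular form.
\end{thm}

Since $w_\pi\leq n-1$, this already gives $n\geq12$. For the degree bound put
\[
b_\pi=1+\lfloor m_\pi^2/4\rfloor-3m_\pi-2\beta_\pi,\qquad g_\pi=w_\pi+1-m_\pi.
\]

\begin{lemma}\label{lem:numbers}
For all $\pi\in c^+$ we have $b_\pi+g_\pi\geq6$ and $2b_\pi+w_\pi\geq1$.
\end{lemma}
\begin{proof}
The discriminant is positive on the imaginary axis, so it has $\beta=0$, $b=-4$ and $g=10$. In the other cases of rank $2$, $3$, $4$ we have $b\geq-6,-8,-9$ and $w\geq15,22,19$, respectively. This suffices. For $m\geq5$ we have $w\geq23$ and $b\geq\lfloor(m-6)^2/4\rfloor-10$, as well as $b+g\geq\lfloor(m-8)^2/4\rfloor-16+w$.
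\end{proof}

\subsection{A coarser filtration}
The cohomology of the individual modules $\cI_\psi$ is too large for our purpose. We must keep consecutive characters together, in order to retain the cancellation in $\BarC(A)$.

A link between the characters of weights $p\pm\frac12$ is said to have \emph{position} $p$. Call it \emph{special} if $p=\mu(\pi)$ for some $\pi\in c^+$ with $\beta_\pi=1$. All links between members of $c^+$ are special as well. By Lemma \ref{lem:triangular}, the module $\cF_c$ has a finite filtration with the graded pieces
\[
G^U=\cF_c^U\Big/\sum_{\ell\notin U\text{ special}}\cF_c^{U\cup\{\ell\}},
\]
where $U$ runs through the sets of special links.

Fix $U$, and let $\hat U$ be its union with all non-special links. We call the segments $Q_1,\dots,Q_l$ of $\hat U$ the \emph{pieces}, and list them as before by decreasing mean weight. For a set $\psi$ of links let $\psi_j$ be its part inside $Q_j$.

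\begin{prop}\label{prop:CT}
The constant term induces an isomorphism
\[
G^U\cong\Ind(\cF_{Q_1}^{U_1}\otimes\dots\otimes\cF_{Q_l}^{U_l}).
\]
\end{prop}
\begin{proof}
Take the component of the constant term with supports $(Q_1,\dots,Q_l)$. A link between two pieces is not reversed in any ordering that refines the order of the pieces. So the map kills $\cF_c^{\{\ell\}}$ for every special $\ell\notin U$. For $U\subseteq\psi\subseteq\hat U$ it sends $\cF_c^\psi$ into $\Ind(\bigotimes_j\cF_{Q_j}^{\psi_j})$.

Filter both sides by the cardinality of $\psi$. By Lemma \ref{lem:triangular}, the graded map is a sum of maps $\cI_\psi\to\cI'_\psi$, where $\cI'_\psi=\Ind(\bigotimes_j\cI_{\psi_j})$ is induced from the same segments in a possibly different order. Let $M(\nu)$ be the standard intertwining operator between the two orders. By the constant term formula, the graded map sends $Pf_\nu|_{\nu=0}$ to the constant Laurent coefficient of $P(M(\nu)f_\nu)$. It therefore suffices to show that $M(\nu)$ is holomorphic and invertible at $\nu=0$.

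The operator $M(\nu)$ is a product of operators that exchange two segments. Two segments of characters have the same relative order on both sides, and so do two segments in $c^+$. So we need only exchange a segment $\chi$ of characters, contained in a piece $Q$, with a segment $\delta=\{\pi^u|\det|^p\mid p\in\Sigma\}$ in $c^+$. This happens only if
\begin{equation}\label{equ:between}
\mu(\delta)\text{ lies weakly between }\mu(\chi)\text{ and }\mu(Q).
\end{equation}
Embed $\chi$ and $\delta$ into the modules induced from their cuspidal supports. Up to inversion, the exchange is then the restriction of a product of rank one operators, one for each weight $x$ of $\chi$ and each $p\in\Sigma$. On vectors of level one such an operator is a non-zero constant times
\[
\frac{L^*(y,\tilde\pi^u)}{L^*(y+1,\tilde\pi^u)}\,N_\infty(y),\qquad y=x-p+\nu_0.
\]
Here $\nu_0$ is the difference of the two relevant coordinates of $\nu$, the tilde denotes the contragredient, and $N_\infty$ is the normalized archimedean operator \cite[Section I]{MW}. We show that both the $N_\infty$ and the product of the scalars are holomorphic and invertible at $\nu_0=0$. The exchange and its inverse are then both holomorphic.

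\emph{The archimedean operators.} Let $e$ be a weight of $\pi^u$. The sets $e+\Sigma$ and $Q$ consist of consecutive weights and are disjoint. By \eqref{equ:between}, $\mu(\delta)$ lies between the extreme weights of $Q$. Hence $e\neq0$, and $e+\Sigma$ lies above $Q$ if $e>0$ and below $Q$ if $e<0$. So $\pi_\infty^u$ is induced from discrete series $D_e$ only, and $|x-p|<e$ for each of them.

For real $|y|<e$, the representation of $\GL(3,\R)$ induced from $|\cdot|^y\otimes D_e$ is irreducible, by Speh's criterion (see \cite{Moeglin}). For $y\geq0$ its normalized operator is holomorphic and non-zero \cite[Section I]{MW}, hence invertible. For $y<0$ it is the inverse of the opposite operator, to which the same argument applies. Thus $N_\infty$ is holomorphic and invertible at $x-p$.

\emph{The scalars.} Let $\chi$ have the weights $u+\frac12,\dots,v-\frac12$. The product of the scalars telescopes to
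\[
\prod_{p\in\Sigma}\frac{L^*(\frac12+u-p+\nu_0,\tilde\pi^u)}{L^*(\frac12+v-p+\nu_0,\tilde\pi^u)}.
\]
At $\nu_0=0$ all arguments lie in $\frac12\Z$. The function $L^*$ is entire, and it has no zeros outside $0<\operatorname{Re}s<1$ by \cite{JSnonvanishing} and the functional equation. So the product is holomorphic and non-zero, unless $\beta_\pi=1$ and exactly one of $u,v$ lies in $\Sigma$.

Suppose that $\beta_\pi=1$, $u\in\Sigma$ and $v\notin\Sigma$. Then $v>\max\Sigma$, so $\mu(\chi)=(u+v)/2>\mu(\delta)$. A link of $Q$ at position $u$ would be special, hence in $U\subseteq\psi$. This is impossible, as $\chi$ ends there. So $\chi$ is the lowest segment in $Q$, and $\mu(Q)\geq\mu(\chi)>\mu(\delta)$. This contradicts \eqref{equ:between}. The case $v\in\Sigma$, $u\notin\Sigma$ is symmetric.
\end{proof}

\subsection{The cohomology of the pieces}
Let $\iota$ be the number of pairs of weights $x<y$ such that $x$ lies in an earlier piece than $y$. Shapiro's lemma, Kostant's theorem and Wigner's lemma give, as in \cite[III.3.3]{BW},
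\begin{equation}\label{equ:Kostant}
h_i^\eps(G^U)\cong\bigoplus_{\iota+i_1+\dots+i_l=i}\ \bigotimes_jh^0_{i_j}(\cF_{Q_j}^{U_j}\otimes V_j).
\end{equation}
Here $V_j$ is an irreducible finite dimensional representation whose infinitesimal character is opposite to that of $Q_j$. Indeed, only one Kostant constituent of $H^\bullet(\mathfrak n)$ has the required infinitesimal character. Its degree counts the pairs as above with $x>y$, and so equals $\dim\mathfrak n-\iota$.

\begin{lemma}\label{lem:pieces}
Suppose that the $j$-th factor in \eqref{equ:Kostant} is non-zero.
\begin{enumerate}[(i)]
\item If $Q_j$ consists of $a$ characters, then $i_j\geq2a-1-2|U_j|$.
\item If $Q_j$ consists of $a$ representations of rank $m\geq2$, then
\[
i_j\geq1+a\lfloor m^2/4\rfloor+\tbinom a2\tbinom m2.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In (i) the representation $V_j$ is one dimensional. By Proposition \ref{prop:weighted} and Lemma \ref{lem:two cases}(i), the factor is $H_{i_j-1}(K_a^{U_j})_{\one_a}$ for one of the two twists. Both $\cM^0$ and $\cM^1$ vanish in rank $k$ below degree $2k-1$. A word in $K_a^{U_j}$ has at most $|U_j|+1$ letters. Filtering by word length and using Proposition \ref{prop:trivial}, we get $i_j-1\geq2a-2(|U_j|+1)$.

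In (ii) we have $\cF_{Q_j}^{U_j}=\delta\otimes\C[\log|\det|]$, where $\delta$ is the discrete representation of the segment $Q_j$. Up to a twist, $\delta_\infty$ is unitarily induced from $\lfloor m/2\rfloor$ Speh representations of $\GL(2a,\R)$ and, for odd $m$, a character of $\GL(a,\R)$. It is a module $A_{\mathfrak q}(\lambda)$ with Levi subgroup $\GL(a,\C)^{\lfloor m/2\rfloor}\times\GL(a,\R)^{\kappa}$, where $\kappa=m-2\lfloor m/2\rfloor$ \cite{Speh,VZ}. By \cite{VZ}, its relative $\mathfrak{sl}_{am}$-cohomology vanishes above degree $\dim X_{am}-R_{\mathfrak q}$, where
\[
R_{\mathfrak q}=\tfrac12\Big(\tbinom{am+1}2-\lfloor m/2\rfloor a^2-\kappa\tbinom{a+1}2\Big)=a\lfloor m^2/4\rfloor+\tbinom a2\tbinom m2.
\]
Thus $i_j\geq1+R_{\mathfrak q}$.
\end{proof}

\subsection{End of proof of Theorem \ref{thm:3}}
Suppose that $h_i^\eps(G^U)\neq0$. We must show that $i-2n\geq5$. Sums over $\pi$ below run over $c^+$, and we put $D=|c^+|\geq1$.

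Order $c$ by pieces, and inside each piece by decreasing mean weight. An \emph{inversion} is a pair of weights $x<y$ such that $x$ belongs to an earlier member of $c$ than $y$. In a piece with $a$ members of rank $m$, the weights of any one member differ by at least $a$. So this piece contains $\binom a2\binom m2$ inversions. The total number of inversions is therefore $\inv=\iota+\sum\binom a2\binom m2$, summed over the pieces.

Let $k$ be the number of pieces in $c^+$, and let $r$ be the number of maximal runs of consecutive characters in $c$. There are at most $\sum\beta_\pi$ special links between characters. Each of them either separates two pieces or lies in some $U_j$. So the sum of $1+2|U_j|$ over the pieces of characters is at most $r+2\sum\beta_\pi$. Now \eqref{equ:Kostant} and Lemma \ref{lem:pieces} give
\begin{equation}\label{equ:excess}
i-2n\geq\inv+k-r+\sum(b_\pi+m_\pi-1).
\end{equation}
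The weights of a piece with members of rank $m$ form $m$ intervals. Hence $r-1$ is at most the sum of these $m$ over the $k$ pieces in $c^+$. As $m\geq2$, it follows that
\begin{equation}\label{equ:runs}
k-r\geq-1+\sum(1-m_\pi),\qquad2k-r\geq-1+\sum(2-m_\pi).
\end{equation}

Next we count inversions. Let $\pi\in c^+$ have the extreme weights $x_-<x_+$. Between them lie $g_\pi$ weights $x$ of other members of $c$. Each such $x$ yields the inversion $(x,x_+)$ if its member precedes $\pi$, and the inversion $(x_-,x)$ otherwise. An inversion arises in this way at most twice. If it arises twice, it consists of the smallest weight of one member of $c^+$ and the largest weight of a later one. This happens at most $\binom D2$ times.

All but at most $D+1$ of the runs lie between the extreme weights of some $\pi$. Each of those runs yields an inversion that involves a character, and hence arises only once. Therefore
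\begin{equation}\label{equ:inv}
\inv\geq\sum g_\pi-\tbinom D2,\qquad2\,\inv\geq\sum g_\pi+r-D-1.
\end{equation}

Combine \eqref{equ:excess} with the first inequalities in \eqref{equ:runs}, \eqref{equ:inv} and Lemma \ref{lem:numbers}. This gives
\[
i-2n\geq-1-\tbinom D2+\sum(b_\pi+g_\pi)\geq6D-1-\tbinom D2,
\]
which is at least $5$ for $1\leq D\leq12$. The second inequalities give
\[
2(i-2n)\geq-2+\sum(2b_\pi+w_\pi)\geq D-2,
\]
which is at least $10$ for $D\geq12$. So $i\geq2n+5$ in all cases.\hfill\qed

\section{Consequences and remarks}

\subsection{Proof of Corollary \ref{cor:intro}}
In \cite{BCGP} the Hopf algebra $\bigoplus_gW_0H_c^\bullet(\mathcal A_g)$ is identified with the graded dual of $\cH_\Z/t\cH_\Z$. By \cite{PP} we may use the sharbly structure here. After complexification this dual is $U\fg$, which is a free algebra by Theorem \ref{thm:2}(ii).

For $n=\max S$ the form $\omega_S$ vanishes on $\partial\bar X_n$, by Lemma \ref{lem:forms}. By Proposition \ref{prop:comparison}, $\sigma_S$ is its relative de Rham class. Up to normalization this is the class of \cite{BrownBord} that is used in \cite{BCGP}; compare \cite[Section 1.1]{BPP}. Freeness and injectivity may be tested over $\C$, so (i) follows.

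The degree of $s_S$ exceeds twice its rank by $0$ if $|S|=1$, and by at least $5$ otherwise. By Theorem \ref{thm:3}, the map $\cH^0/t\cH^0\to T_\C(s_S)$ is bijective in degrees $i\leq2n+4$. This gives (ii).

For the same reason, $\cM^0$ agrees with $\Lambda_\C(t)\otimes T_\C(s_3,s_5,\dots)$ in degrees $i\leq2n+3$. There the surjection of Theorem \ref{thm:PW} is a map between spaces of equal finite dimension, hence bijective. Its composition with $\Phi$ is surjective on homology by \cite[Section 8]{PW}. This gives (iii).\hfill\qed

\subsection{Remark on the ranges}
The bound $2n+3$ for bijectivity in Corollary \ref{cor:intro}(iii) is optimal, since $t\,s_{\{3,5\}}$ has rank $6$ and degree $16$. We do not claim that the bound $2n+4$ in Theorem \ref{thm:3} is optimal.

The bound $n\leq11$ in Theorem \ref{thm:3} is optimal. The Euler characteristics of $\cM^0$ and $\cM^1$, graded by rank, have the generating series $(1-x)/(1-x^3)$ and $1/(1+x^2)$. Both have coefficient $1$ at $x^{12}$. On the other hand, Horozov \cite{Horozov} shows that the homological Euler characteristics of $\GL(n,\Z)$ vanish for $n>10$. So $W^\eps$ is non-zero in rank $12$.

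The introduction of \cite{BCGP} reports a mismatch of Euler characteristics already from rank $9$. A direct evaluation of Horozov's formula does not show one. For $\GL(9,\Z)$ it has two non-zero terms, each equal to $-3456/6912$, so the Euler characteristic is $-1$. For $\GL(10,\Z)$ it has a single non-zero term, equal to $1$ for both twists. For $\GL(11,\Z)$ it has none. After the degree shift in \eqref{equ:BS}, these values agree with the two series above.

\end{document}
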